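\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

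\title[Fundamental groups and the integral Hodge conjecture]{Fundamental groups that obstruct the integral Hodge conjecture for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 14C25, 14C30, secondary 14F35, 14G20, 32J27}
\keywords{algebraic cycles, integral Hodge conjecture, K\"ahler groups, Beauville surfaces, Hodge--Tate map}

\begin{abstract}
We show that the topology of a complex projective manifold can force the integral Hodge conjecture for $1$-cycles to fail. For every prime $p\geq5$ we construct a projective group $\Lambda_p$ with first Betti number $2$. On every compact K\"ahler manifold with fundamental group $\Lambda_p$, all curves have degree divisible by $p$ over the Albanese curve, although some integral homology class has degree one. No smooth projective variety with this fundamental group admits a universal $0$-cycle. We also obtain congruences for Chern numbers, and a threefold with representable $\CH_0$-group none of whose deformations admits a universal $0$-cycle. The proof compares two $p$-adic estimates for logarithmic derivatives.
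\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over $\C$. A class in $H_2(X,\Z)$ is a \emph{Hodge class} if all holomorphic $2$-forms vanish on it. The \emph{integral Hodge conjecture for $1$-cycles} holds on $X$ if every such class is an integral combination of classes of curves. It holds \emph{modulo torsion} if this is true in $H_2(X,\Z)/\mathrm{tors}$.

A related property concerns $0$-cycles. A cycle $\Gamma\in\CH^d(\Alb(X)\times X)$ defines an endomorphism $\psi_\Gamma$ of $\Alb(X)$, which sends $t$ to the Abel--Jacobi image of $\Gamma_*(t-0)$.

\begin{definition}[{\cite[Definition 1.1]{Voi25}}]
The cycle $\Gamma$ is a \emph{universal $0$-cycle} for $X$ if $\psi_\Gamma=\Id$.
\end{definition}

The integral Hodge conjecture for $1$-cycles fails on suitable very general hypersurfaces \cite{Kol92}, on the product of an Enriques surface with a very general curve of positive genus \cite{BO20}, and on very general principally polarized abelian varieties of dimension at least $4$ \cite{EGFS25}. Universal $0$-cycles may fail to exist even if $\CH_0(X)$ is \emph{representable}, that is, if the Abel--Jacobi map on $0$-cycles of degree zero is bijective. Voisin \cite{Voi25} found a threefold with these properties, and Alexandrou \cite{Ale26} a surface.

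These results are proved by degeneration. They apply to very general members of a family, or to members with prescribed bad reduction as in \cite{Tot13}. In each case the obstruction disappears on special members: hypersurfaces containing a line, the products of \cite[\S3]{BO20}, Jacobians, and the special varieties of \cite[\S3]{Voi25} and \cite[Example 5.2]{Ale26}.

For cycles of higher dimension, Atiyah--Hirzebruch \cite{AH62} and Totaro \cite{Tot97} found obstructions that depend only on topology. They vanish on $H_2(X,\Z)$, because every such class is represented by an oriented surface. Moreover, Schoen \cite{Sch98} showed that the Tate conjecture for divisors on surfaces implies the integral Tate conjecture for $1$-cycles over $\overline{\F}_\ell$, away from $\ell$. Both facts suggest a negative answer to the following question.

\begin{ques}\label{ques}
Can the homotopy type of $X$ force the integral Hodge conjecture for $1$-cycles to fail, or prevent $X$ from having a universal $0$-cycle?
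\end{ques}

We show that the answer is yes. Our main result needs only the fundamental group, and so it holds in every dimension and at every point of moduli.

\begin{theorem}\label{thm:main}
Let $p\geq5$ be a prime. There is a group $\Lambda_p$ with $b_1(\Lambda_p)=2$ such that the following hold for every compact K\"ahler manifold $X$ with $\pi_1(X)\cong\Lambda_p$, with Albanese map $a\colon X\to E$.
\begin{enumerate}
\item\label{it:top} The map $a_*\colon H_2(X,\Z)\to H_2(E,\Z)=\Z$ is surjective.
\item\label{it:deg} Every curve in $X$ has degree divisible by $p$ over $E$.
\item\label{it:univ} If $X$ is projective, it admits no universal $0$-cycle.
\end{enumerate}
For every $d\geq2$ and every elliptic curve $E$, there is a smooth projective $d$-fold with fundamental group $\Lambda_p$ and Albanese variety $E$.
\end{theorem}

A variant strengthens the theorem of Voisin.

\begin{theorem}\label{thm:threefold}
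For every elliptic curve $E$ there is a smooth projective threefold $T$, with $\Alb(T)\cong E$ and $\CH_0(T)$ representable, such that no smooth projective variety with the same fundamental group as $T$ admits a universal $0$-cycle.
\end{theorem}

Our groups are built from Beauville surfaces $S=(C_1\times C_2)/G$ with $G=(\Z/p)^2$; see \S\ref{subsec:beauville}. Each character of $G$ gives a class in $H^1(S,\Z/p)$, which we call a \emph{Beauville class}. Both theorems rest on the following bound.

\begin{theorem}\label{thm:key}
Let $A$ be any complex abelian variety of dimension $g$. Let $B(A)\subset H^1(A,\Z/p)$ be the span of all classes $\Gamma^*\chi$, where $\chi$ is a Beauville class on some Beauville surface $S$ and $\Gamma\in\CH^2(A\times S)$. Then
$$\dim B(A)\leq g.$$
\end{theorem}

To prove it, we give $\C$ a $p$-adic absolute value and represent classes in $H^1(-,\Z/p)$ by rational functions. A Beauville class has two presentations, one from each curve $C_i$. They give two incompatible differential equations modulo $p$, which force its logarithmic derivative to have size at most $|p|^{1/(p-2)}$. On an abelian variety, the logarithmic derivative is the Hodge--Tate map, whose cokernel is killed by $p^{1/(p-1)}$. No assumption is made on the reduction of $S$ or of $A$. The statement of Theorem \ref{thm:key} is false in every positive characteristic $\ell\neq p$; see Proposition \ref{prop:charl}.

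For the integral Hodge conjecture we obtain the following.

\begin{corollary}\label{cor:ihc}
Let $X$ be a smooth projective complex variety.
\begin{enumerate}
\item\label{it:nontorsion} If $\pi_1(X)\cong\Lambda_p$ and $b_2(X)\leq b_2(\Lambda_p)+1$, then the integral Hodge conjecture for $1$-cycles fails on $X$ modulo torsion. Such varieties exist in every dimension $d\geq3$, with any prescribed Albanese curve.
\item\label{it:torsion} Suppose that $X$ is homotopy equivalent to the product of a Beauville surface and a curve of genus $g\geq1$. Then the torsion subgroup of $H_2(X,\Z)$, modulo its algebraic classes, surjects onto $(\Z/p)^{2g}$.
\end{enumerate}
\end{corollary}

Since Chern classes and divisor classes are algebraic, Theorem \ref{thm:main} also restricts the topology of projective manifolds.

\begin{corollary}\label{cor:topology}
\leavevmode
\begin{enumerate}
\item\label{it:chern} If $X$ is smooth projective with $\pi_1(X)\cong\Lambda_p$, then all Chern numbers of a smooth Albanese fibre are divisible by $p$. If $X$ is a surface, this fibre has genus congruent to $1$ modulo $p$.
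\item\label{it:symplectic} There is a smooth projective threefold with fundamental group $\Lambda_5$ whose symplectic blow-up along some connected symplectic surface is not homotopy equivalent to any compact K\"ahler manifold.
\end{enumerate}
\end{corollary}

Several ingredients come from earlier work. Benoist and Ottem \cite[\S1]{BO20} expressed the integral Hodge conjecture on a product in terms of the classes $\Gamma^*\chi$. Voisin \cite[\S3]{Voi25} passed from such classes to universal $0$-cycles by means of an \'etale cover of the product, and \S\ref{sec:construction} follows her construction. Like Alexandrou \cite{Ale26}, we keep the Albanese variety fixed and test correspondences at a valuation of its function field. The use of residue characteristic $p$ to control cohomology modulo $p$ goes back to Bloch and Esnault \cite{BE96}, who assume good ordinary reduction. The recovery of Beauville surfaces from fundamental groups is due to Catanese \cite{Cat00,Cat03}. The new point is the estimate of Lemma \ref{lem:beauville}, and its comparison with the Hodge--Tate map. We do not treat the primes $2$ and $3$.

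Section \ref{sec:prelim} fixes notation and states the two main results that we quote. Theorem \ref{thm:key} is proved in \S\ref{sec:obstruction}. In \S\ref{sec:construction} we construct the groups and produce holomorphic maps to Beauville surfaces. The remaining statements are proved in \S\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $p\geq5$ is a prime and $G=(\Z/p)^2$. Varieties are complex unless stated otherwise, and manifolds are connected.

We fix an isomorphism of fields $\C\cong\overline{\Q}_p$. The symbol $|\cdot|$ always denotes the resulting $p$-adic absolute value on $\C$. Its valuation ring is $\cO$, and its value group is $p^{\Q}$. We put
$$\varepsilon:=|p|^{1/(p-2)},\qquad\text{so that}\qquad |p|<\varepsilon<|p|^{1/(p-1)}.$$

A \emph{valued field} is an extension $F$ of $\C$ with an absolute value extending $|\cdot|$. We give $F^2$ the maximum norm $\|\cdot\|$. All derivations are $\C$-linear. For a derivation $D$ of $F$, we set
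$$\|D\|:=\sup_{f\in F^*}|Df|/|f|.$$

\subsection{Cohomology}\label{subsec:cohomology}
We fix a primitive $p$-th root of unity, and identify Betti and \'etale cohomology with coefficients in $\Z/p\cong\mu_p$. For a field $F\supset\C$, Kummer theory gives
$$H^1(F,\Z/p)=F^*/F^{*p},\qquad H^1(F,G)=G\otimes F^*.$$
Under the first identification, corestriction is the norm.

Let $Y$ and $X$ be smooth projective varieties, with $d=\dim X$ and $K=\C(Y)$. A cycle $\Gamma\in\CH^d(Y\times X)$ induces a map $\Gamma^*\colon H^1(X,\Z/p)\to H^1(Y,\Z/p)$. Suppose that its generic fibre in $\CH_0(X_K)$ is represented by $\sum_jn_j[s_j]$. Then
\begin{equation}\label{eq:norm}
(\Gamma^*\chi)|_K=\prod_jN_{K(s_j)/K}\bigl(\chi(s_j)\bigr)^{n_j}\quad\text{in }K^*/K^{*p}.
\end{equation}
By the moving lemma for $0$-cycles, the points $s_j$ can be chosen in any given dense open subset of $X_K$.

\subsection{Two theorems from the literature}

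\begin{theorem}[{Catanese \cite[Theorem 4.3]{Cat03}}]\label{thm:catanese}
Let $X$ be a compact K\"ahler manifold and $C$ a compact Riemann surface of genus at least $2$. Let $\psi\colon\pi_1(X)\to\pi_1(C)$ be a surjection with finitely generated kernel. Then there is a holomorphic map $f\colon X\to C'$ with connected fibres onto a compact Riemann surface, such that $\psi=f_*$ under an isomorphism $\pi_1(C')\cong\pi_1(C)$.
\end{theorem}

Let $\mathcal H$ be a $p$-divisible group over the completion $\widehat\cO$ of $\cO$, with Cartier dual $\mathcal H^D$ and module of invariant differentials $\omega$. An element $h\in T_p(\mathcal H^D)$ is a homomorphism $\mathcal H\to\mu_{p^\infty}$. The \emph{Hodge--Tate map} sends it to $h^*(dT/T)\in\omega$.

\begin{theorem}[{Fargues, after Faltings \cite[Th\'eor\`eme II.1.1]{Far08}}]\label{thm:fargues}
The cokernel of the Hodge--Tate map $T_p(\mathcal H^D)\otimes_{\Z_p}\widehat\cO\to\omega$ is killed by every $c\in\widehat\cO$ with $|c|<|p|^{1/(p-1)}$.
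\end{theorem}

\subsection{Beauville surfaces}\label{subsec:beauville}
Let $C\to\PP^1$ be a connected Galois cover with group $G$, branched at exactly three points. It has genus $(p-1)(p-2)/2\geq6$. Away from the branch points, its class is $\sum_{i=0}^2a_i\otimes l_i$. Here $l_i$ is a linear form vanishing at the $i$-th branch point, $a_i\in G$ generates the inertia group there, and $a_0+a_1+a_2=0$. Since the cover is connected, any two of the $a_i$ form a basis of $G$. Conversely, every such triple defines a cover.

We lift the $a_i$ to vectors in $\Z^2$ with sum zero. After a change of coordinates, the branch points are the points $[a_i]\in\PP^1$, and $l_i(x)=\det(a_i,x)$.

In this paper, a \emph{Beauville surface} is a quotient
$$S=(C_1\times C_2)/G,$$
where $C_1$ and $C_2$ are two such covers and the diagonal action is free; see \cite{Bea78,Cat00}. Let $(a_i)$ and $(b_j)$ be the two triples. Freeness means that they span six distinct lines in $G$.

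\begin{example}
For every $p\geq5$ one can take
$$(a_i)=\bigl((1,0),(0,1),(-1,-1)\bigr),\qquad(b_j)=\bigl((1,2),(-2,-1),(1,-1)\bigr).$$
\end{example}

The surface $S$ is aspherical and has $b_1(S)=0$. For $p=5$ we have $\chi(\cO_S)=1$, so that $p_g(S)=0$. In that case $\CH_0(S)=\Z$, because Bloch's conjecture holds for surfaces dominated by a product of curves \cite{Kim05}.

Let $\tau_S\in H^1(S,G)=\Hom(\pi_1(S),G)$ be the class of the cover $C_1\times C_2\to S$. The \emph{Beauville classes} are the classes $u\circ\tau_S$ with $u\in\Hom(G,\Z/p)$.

The surface $S$ maps to both $C_1/G=\PP^1$ and $C_2/G=\PP^1$. Let $U\subset S$ be the open set where both maps avoid the branch points. Over $U$, the cover $C_1\times C_2\to S$ is the pullback of either cover $C_i\to\PP^1$. Hence, if $s\in U(F)$ has images with homogeneous coordinates $x,y\in F^2$, then
\begin{equation}\label{eq:two}
\tau_S(s)=\sum_ia_i\otimes\det(a_i,x)=\sum_jb_j\otimes\det(b_j,y)\quad\text{in }G\otimes F^*.
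\end{equation}

\section{A $p$-adic obstruction to the existence of correspondences}\label{sec:obstruction}

The proof of Theorem \ref{thm:key} uses three lemmas. The first bounds Beauville classes at points over an arbitrary valued field.

\begin{lemma}\label{lem:beauville}
Let $F$ be a valued field with a derivation $D$ such that $0<\|D\|<\infty$. Let $\chi$ be a Beauville class on $S$, and let $s\in U(F)$. Then $\chi(s)$ is represented by an element $f\in F^*$ with
$$|Df/f|\leq\varepsilon\,\|D\|.$$
\end{lemma}

\begin{proof}
Put $\lambda=\|D\|$. With $x,y$ as in \eqref{eq:two}, define vectors in $F^2$ by
$$\alpha=\sum_i\frac{\det(a_i,Dx)}{\det(a_i,x)}\,a_i,\qquad\beta=\sum_j\frac{\det(b_j,Dy)}{\det(b_j,y)}\,b_j.$$
They do not change when $x$ and $y$ are rescaled, since each triple has sum zero. Their coordinates are logarithmic derivatives of representatives of the two components of $\tau_S(s)$. The logarithmic derivative of a $p$-th power has absolute value at most $|p|\lambda$. Thus \eqref{eq:two} gives
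\begin{equation}\label{eq:congruence}
\|\alpha\|\leq\lambda,\qquad\|\alpha-\beta\|\leq|p|\lambda.
\end{equation}
Set $r=\|\alpha\|/\lambda\leq1$. The class $\chi$ is an integral combination of the components of $\tau_S$, so it suffices to show that $r^{p-2}\leq|p|$. We may assume that $r>|p|$.

\smallskip
\emph{Step 1: two differential equations.} Write $W(x)=\det(x,Dx)$, and define binary cubic forms over $\Z_{(p)}$ by
$$P(x)=-\frac{\prod_i\det(a_i,x)}{\det(a_0,a_1)^2},\qquad Q(y)=-\frac{\prod_j\det(b_j,y)}{\det(b_0,b_1)^2}.$$
Their reductions modulo $p$ are non-zero and have no common root. We have
\begin{equation}\label{eq:wronskian}
\alpha=\frac{W(x)}{P(x)}\,x,\qquad\beta=\frac{W(y)}{Q(y)}\,y.
\end{equation}
Indeed, the first formula is compatible with the simultaneous action of $\mathrm{GL}_2(\Q)$ on $x$ and on the $a_i$. So we may take $a_0=(1,0)$ and $a_1=(0,1)$. For $x=(u,v)$ it then reads
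$$\Bigl(\frac{Dv}{v}-\frac{D(u-v)}{u-v},\ \frac{Du}{u}-\frac{D(u-v)}{u-v}\Bigr)=\frac{u\,Dv-v\,Du}{uv(u-v)}\,(u,v),$$
which is immediate. The second formula is the same.

Rescale $x$ so that $\|x\|=1$, and put $\theta=W(x)/P(x)$. Then $|\theta|=r\lambda$. Since $r>|p|$, the vector $\beta$ is non-zero. It is proportional to $y$, so we may rescale $y$ to be $\beta/\theta$. Now \eqref{eq:congruence} and \eqref{eq:wronskian} become
\begin{equation}\label{eq:ode}
W(x)=\theta P(x),\qquad W(y)=\theta Q(y),\qquad\|x-y\|\leq|p|/r<1.
\end{equation}
In particular $\|y\|=1$.

\smallskip
\emph{Step 2: an upper bound.} Put $\Phi=P-Q$. By \eqref{eq:ode},
$$\theta\,\Phi(x)=\det(x-y,Dx)+\det\bigl(y,D(x-y)\bigr)+\theta\bigl(Q(y)-Q(x)\bigr).$$
Each term on the right has absolute value at most $\lambda\|x-y\|\leq\lambda|p|/r$. Therefore
\begin{equation}\label{eq:upper}
r^2\,|\Phi(x)|\leq|p|.
\end{equation}

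\smallskip
\emph{Step 3: a lower bound.} If $|\Phi(x)|=1$, then \eqref{eq:upper} finishes the proof. Suppose that $|\Phi(x)|<1$. Then $|P(x)|=1$, since otherwise the reduction of $x$ would be a common root of $P$ and $Q$. Hence $|W(x)|=r\lambda$.

The reduction of $\Phi$ is non-zero. So $\Phi=m_1m_2m_3$, where each $m_i$ is a linear form over $\cO$ with non-zero reduction. Choose a linear form $m_i'$ over $\cO$ such that the pair $(m_i,m_i')$ has determinant one. Then
$$W(x)=m_i(x)\,D\bigl(m_i'(x)\bigr)-m_i'(x)\,D\bigl(m_i(x)\bigr),$$
so $|W(x)|\leq\lambda|m_i(x)|$. It follows that $|m_i(x)|\geq r$ for all $i$. Thus $|\Phi(x)|\geq r^3$, and \eqref{eq:upper} gives $r^5\leq|p|$. This settles the case $p\geq7$.

Let $p=5$. Each of the six points of $\PP^1(\F_5)$ is a root of exactly one of $P$ and $Q$ modulo $5$. So the reduction of $\Phi$ has no rational root. It is therefore irreducible, and has three distinct roots. Hence $|m_i(x)|<1$ for at most one $i$, and $|\Phi(x)|\geq r$. Now \eqref{eq:upper} gives $r^3\leq|5|$, as required.
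\end{proof}

The norm of a derivation can grow in a finite extension. The trace compensates for this growth.

\begin{lemma}\label{lem:trace}
Let $L$ be a complete valued field with value group $p^\Q$, and let $D\neq0$ be a derivation of $L$ with $\|D\|\leq1$. Let $L'/L$ be a finite extension, and let $D'$ be the extension of $D$ to $L'$. Then $0<\|D'\|<\infty$, and
$$|\Tr_{L'/L}(u)|\leq|u|/\|D'\|\qquad\text{for all }u\in L'.$$
\end{lemma}

\begin{proof}
In any basis of $L'$ over $L$ we have $D'=D+N$, where $D$ acts on the coordinates and $N$ is a matrix over $L$. All norms on $L'$ are equivalent, so $\|D'\|$ is finite. It is non-zero because $D\neq0$.

Let $f,h\in L'$ have absolute value at most one. They are integral over the valuation ring $L^\circ$ of $L$. So the $L^\circ[f,h]$-span of a basis of $L'$ is a finitely generated torsion-free $L^\circ$-module, and hence is free. In a basis of this module, multiplication by $f$ and $h$ is given by commuting matrices $M_f$ and $M_h$ over $L^\circ$. Multiplication by $D'f$ is the commutator of $D'$ with multiplication by $f$, so its matrix is $D(M_f)+[N,M_f]$. Since $\tr(M_h[N,M_f])=\tr(N[M_f,M_h])=0$, we obtain
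$$\Tr_{L'/L}(h\,D'f)=\tr\bigl(M_h\,D(M_f)\bigr)\in L^\circ.$$

The value group of $L'$ is again $p^\Q=|\C^*|$. Rescaling $h$ by a constant, we deduce that $|\Tr_{L'/L}(h\,D'f)|\leq|h|$ for all $h\in L'$. Thus $|\Tr_{L'/L}(u)|\cdot|D'f|\leq|u|$ whenever $|f|=1$. Rescaling by constants also shows that $\|D'\|$ is the supremum of $|D'f|$ over such $f$.
\end{proof}

Now let $A$ be an abelian variety of dimension $g$, with function field $K$. Through $\C\cong\overline\Q_p$, it is defined over a finite extension of $\Q_p$ over which it has semistable reduction. Let $\mathcal A$ be the base change to $\cO$ of the identity component of the N\'eron model.

Let $R$ be the local ring of $\mathcal A$ at the generic point $\xi$ of the special fibre. Over each finite extension of the ground field, the corresponding local ring is a discrete valuation ring with a uniformizer from that extension. So $R$ is a valuation ring, and it makes $K$ a valued field with value group $p^\Q$. Multiplication by $p$ is surjective on the semi-abelian special fibre, so $[p]^*\colon K\to K$ preserves the absolute value.

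Let $\omega_1,\dots,\omega_g$ be a basis of the $\cO$-module $\omega$ of invariant differentials on $\mathcal A$. The dual invariant derivations $D_1,\dots,D_g$ preserve $R$, so $\|D_i\|\leq1$ on $K$.

The formal group of $\mathcal A$ has finite height. It defines a connected $p$-divisible group $\mathcal H$ with module of invariant differentials $\omega$. Put $H=\mathcal H[p]$, a finite flat local subgroup scheme of $\mathcal A$. If $I\subset\cO(H)$ is the augmentation ideal, then $I/I^2=\omega/p\omega$.

A class $\eta\in H^1(A,\Z/p)$ is a character $A[p]\to\mu_p$. The Cartier dual of $H$ is finite over $\cO$, so the restriction of $\eta$ to $H(\C)$ extends to a homomorphism $h_\eta\colon H\to\mu_p$. We regard $h_\eta$ as a function on $H$ and define
$$\HT(\eta):=h_\eta^*(dT/T)=(h_\eta-1)\bmod I^2\ \in\ \omega/p\omega.$$
This is additive in $\eta$. Every character of $H(\C)$ extends to $A[p]$. Hence Theorem \ref{thm:fargues}, reduced modulo $p$, gives
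\begin{equation}\label{eq:span}
c\cdot(\omega/p\omega)\subset\sum_\eta\cO\cdot\HT(\eta)\qquad\text{whenever }|c|<|p|^{1/(p-1)}.
\end{equation}

The third lemma is the familiar description of this map by logarithmic derivatives; compare \cite{Col84}.

\begin{lemma}\label{lem:ht}
Write $\HT(\eta)=\sum_ic_i\omega_i$ with $c_i\in\cO$. Then $\eta|_K$ is represented, up to sign, by an element $\varphi\in K^*$ with
$$|D_i\varphi/\varphi-c_i|\leq|p|\qquad\text{for all }i.$$
\end{lemma}

\begin{proof}
The cover $[p]\colon A\to A$ is Galois with group $A[p]$. Choose $z\in K^*$ with $z(\,\cdot+t)=\eta(t)z$ for all $t\in A[p]$, and rescale it by a constant so that $z\in R^*$. Then $z^p=[p]^*\varphi$, where $\varphi$ represents $\pm\eta|_K$. Since $D_i\circ[p]^*=p\,[p]^*\circ D_i$, we have
$$D_iz/z=[p]^*(D_i\varphi/\varphi).$$
As $[p]^*$ is an isometry, it suffices to show that $D_iz\equiv c_iz$ modulo $pR$.

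The ring $R\otimes_\cO\cO(H)$ is local, and addition maps its closed point to $\xi$. So translation by $H$ gives a homomorphism $\mu\colon R\to R\otimes_\cO\cO(H)$. We have $\mu(z)=z\otimes h_\eta$. Indeed, by flatness this can be checked after inverting $p$, where it is the defining property of $z$ for $t\in H(\C)$. Modulo $I^2$, the two sides are
$$z\otimes1+\sum_iD_iz\otimes\omega_i\qquad\text{and}\qquad z\otimes1+\sum_ic_iz\otimes\omega_i.$$
Comparing them in $R\otimes\omega/p\omega$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Choose $\varpi\in\cO$ with $|\varpi|=\varepsilon$, and consider the subspace
$$B':=\{\eta\in H^1(A,\Z/p)\mid\HT(\eta)\in\varpi\cdot(\omega/p\omega)\}.$$
We show that $B(A)\subset B'$ and that $\dim B'\leq g$.

Let $\eta=\Gamma^*\chi$, and represent the generic fibre of $\Gamma$ by a $0$-cycle $\sum_jn_j[s_j]$ on $U_K$. Fix $D=D_i$. It extends by continuity to the completion $L$ of $K$, with $\|D\|\leq1$. Choose $f_j\in K(s_j)^*$ representing $\chi(s_j)$, and write $K(s_j)\otimes_KL=\prod_\nu L_\nu$ as a product of fields. Let $D_{(\nu)}$ be the extension of $D$ to $L_\nu$.

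Two representatives of a class differ by a $p$-th power, and $|p|<\varepsilon$. So the bound of Lemma \ref{lem:beauville} holds for every representative. In $L_\nu$ it gives
$$|D_{(\nu)}f_j/f_j|\leq\varepsilon\,\|D_{(\nu)}\|.$$
Writing $N$ for the norm from $K(s_j)$ to $K$, we get from Lemma \ref{lem:trace} that
$$\Bigl|\frac{D(Nf_j)}{Nf_j}\Bigr|=\Bigl|\sum_\nu\Tr_{L_\nu/L}\Bigl(\frac{D_{(\nu)}f_j}{f_j}\Bigr)\Bigr|\leq\varepsilon.$$
By \eqref{eq:norm}, every representative $\varphi$ of $\pm\eta|_K$ therefore satisfies $|D_i\varphi/\varphi|\leq\varepsilon$. This holds for all $i$, so $\eta\in B'$ by Lemma \ref{lem:ht}.

Suppose that $B'$ has codimension $m<g$, and let $\eta_1,\dots,\eta_m$ span a complement. Lift the elements $\HT(\eta_j)$ to $\omega\cong\cO^g$. Since $\cO$ is a valuation ring, some surjective linear form $\sigma\colon\omega\to\cO$ vanishes on these $m$ lifts. Then $\sigma(\HT(\eta))\in\varpi\cO/p\cO$ for every $\eta$. By \eqref{eq:span}, every $c$ with $|c|<|p|^{1/(p-1)}$ lies in $\varpi\cO$. This is false, because $\varepsilon<|p|^{1/(p-1)}$. Hence $B'$ has codimension at least $g$ in the $2g$-dimensional space $H^1(A,\Z/p)$.
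\end{proof}

\begin{corollary}\label{cor:curves}
Let $A$ be an abelian variety of dimension $g$. There is a subspace $V\subset H^1(A,\Z/p)$ of dimension at least $g$ with the following property. For every smooth projective curve $Z$, all morphisms $f\colon Z\to A$ and $s\colon Z\to S$ with $S$ a Beauville surface, and every Beauville class $\chi$ on $S$,
$$\int_Zf^*\eta\cup s^*\chi=0\qquad\text{for all }\eta\in V.$$
\end{corollary}

\begin{proof}
Let $\mathcal P$ be the Poincar\'e bundle on $\widehat A\times A$. Its first Chern class identifies $H^1(\widehat A,\Z/p)$ with the dual of $H^1(A,\Z/p)$. Put
$$\Gamma=(\Id\times s)_*(\Id\times f)^*c_1(\mathcal P)\in\CH^2(\widehat A\times S).$$
By the projection formula, $\Gamma^*\chi$ is, up to sign, the linear form $\eta\mapsto\int_Zf^*\eta\cup s^*\chi$. So we may take for $V$ the annihilator of $B(\widehat A)$.
\end{proof}

The next result is not used later. It shows that Theorem \ref{thm:key} is special to characteristic zero. The construction of \S\ref{subsec:beauville} works in any characteristic $\ell\neq p$.

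\begin{proposition}\label{prop:charl}
Let $\ell\neq p$ be a prime, and let $\chi\neq0$ be a Beauville class on a Beauville surface $S$ over $\overline{\F}_\ell$. There is a non-zero abelian variety $A$ over $\overline\F_\ell$ such that every class in $H^1(A,\Z/p)$ has the form $\Gamma^*\chi$ with $\Gamma\in\CH^2(A\times S)$.
\end{proposition}

\begin{proof}
Choose a Lefschetz pencil on $S$, defined over a finite field. By the weak Lefschetz theorem, $\chi$ is non-zero on the smooth members, so their genus $g$ is positive. Since $b_1(S)=0$, the geometric monodromy group is open in $\mathrm{Sp}_{2g}(\Z_p)$ by the theorem of Kazhdan--Margulis \cite[Th\'eor\`eme 5.10]{Del74}.

Some $Y\in\mathfrak{sp}_{2g}(\F_p)$ acts irreducibly on $\F_p^{2g}$. For example, let $y\in\F_{p^{2g}}$ be a square root of a generator of $\F_{p^g}^*$. Then multiplication by $y$ is such an element for the symplectic form $\Tr_{\F_{p^{2g}}/\F_p}(y\,u\,v^{p^g})$.

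For large $n$, the monodromy group contains an element congruent to $1+p^nY$ modulo $p^{n+1}$. By the Chebotarev density theorem, some smooth member $Z$, defined over a finite field, has Frobenius conjugate to this element modulo $p^{n+1}$. The Frobenius endomorphism of $A=\Jac(Z)$ is then $1+p^n\psi$, where $\psi$ is an endomorphism of $A$ acting irreducibly on $H^1(A,\Z/p)$. The classes $\Gamma^*\chi$ form a subspace stable under $\psi$. It is non-zero, because the Poincar\'e divisor on $A\times Z$ gives the class $\chi|_Z$. So it is all of $H^1(A,\Z/p)$.
\end{proof}

\section{Groups built from Beauville surfaces}\label{sec:construction}

Fix a Beauville surface $S=(C_1\times C_2)/G$. Write $\Pi=\pi_1(S)$ and $\tau=\tau_S\colon\Pi\to G$. We first show that suitable surjections onto $\Pi$ come from holomorphic maps. The argument is a variant of those in \cite{Cat00}.

\begin{proposition}\label{prop:maps}
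Let $X$ be a compact K\"ahler manifold, and let $\rho\colon\pi_1(X)\to\Pi$ be a surjection with finitely generated kernel. Then there are a Beauville surface $S'$ and a holomorphic map $s\colon X\to S'$ such that $s^*\tau_{S'}=\tau\circ\rho$, and such that $s_*=\rho$ under an isomorphism $\pi_1(S')\cong\Pi$.
\end{proposition}

\begin{proof}
Let $X'\to X$ be the $G$-cover defined by $\tau\circ\rho$. Then $\rho$ restricts to a surjection
$$(\psi_1,\psi_2)\colon\pi_1(X')\longrightarrow\pi_1(C_1)\times\pi_1(C_2).$$
The kernel of $\psi_i$ is an extension of a surface group by $\ker\rho$, so it is finitely generated. By Theorem \ref{thm:catanese}, $\psi_i$ is induced by a holomorphic map $f_i\colon X'\to C_i'$ with connected fibres.

The map $\psi_i^*\colon H^1(C_i,\Q)\to H^1(X',\Q)$ is $G$-equivariant, and its image is $f_i^*H^1(C_i',\Q)$. Hence $G$ preserves the space $f_i^*H^0(C_i',\Omega^1)$. These forms therefore vanish on every translate of a fibre of $f_i$, so $f_i$ contracts all such translates. It follows that $G$ acts on $C_i'$, that $f_i$ is equivariant, and that
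$$H^1(C_i',\Q)\cong H^1(C_i,\Q)\quad\text{as $G$-modules}.$$

This module is faithful and has no invariants. So $G$ acts faithfully on $C_i'$, with quotient $\PP^1$. By the Lefschetz fixed point formula, each non-zero element of $G$ has as many fixed points on $C_i'$ as on $C_i$. Non-trivial stabilizers are cyclic of order $p$. Thus $C_i'\to\PP^1$ has three branch points, with the same inertia groups as $C_i\to\PP^1$.

Consequently $S'=(C_1'\times C_2')/G$ is a Beauville surface. The equivariant map $(f_1,f_2)$ descends to a map $s\colon X\to S'$, and $s^*\tau_{S'}$ is the class of $X'\to X$. Finally, $s_*$ equals $(\psi_1,\psi_2)$ on $\pi_1(X')$ and induces the identity of $G$. So it is surjective with kernel $\ker\rho$.
\end{proof}

Let $Y$ be a smooth projective variety with $b_1(Y)=0$, and let $t\colon\pi_1(Y)\to G$ be a surjection. Define
$$\Lambda(Y,t):=\{(m,\gamma)\in\Z^2\times\pi_1(Y)\mid m\equiv t(\gamma)\bmod p\}.$$
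This is a normal subgroup of index $p^2$. For an elliptic curve $E$ with $\pi_1(E)=\Z^2$, let
$$q\colon X(E,Y,t)\longrightarrow E\times Y$$
be the corresponding \'etale cover. Explicitly, $X(E,Y,t)=(E'\times Y')/G$, where $E'\to E$ and $Y'\to Y$ are the $G$-covers defined by reduction modulo $p$ and by $t$.

\begin{lemma}\label{lem:cover}
Put $\Lambda=\Lambda(Y,t)$ and $X=X(E,Y,t)$.
\begin{enumerate}
\item\label{it:cohom} Restriction is an isomorphism $H^*(\Z^2\times\pi_1(Y),\Q)\cong H^*(\Lambda,\Q)$. The first projection identifies $H_1(\Lambda,\Z)/\mathrm{tors}$ with $\Z^2$, and $\Alb(X)=E$.
\item\label{it:chow} If $\CH_0(Y)=\Z$, then $\CH_0(X)$ is representable.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Z^2\times\pi_1(Y)$ is generated by $\Lambda$ and the central subgroup $\Z^2$. So the finite quotient by $\Lambda$ acts trivially on $H^*(\Lambda,\Q)$, which gives the isomorphism. In particular $b_1(\Lambda)=2$. Since $\Lambda\to\Z^2$ is surjective, (\ref{it:cohom}) follows.

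Two points in a fibre of $q$ lie on the same copy of $E'$ and differ by a torsion point. Their difference is therefore torsion in $\CH_0(X)$. So $q^*q_*=p^2$ on $\CH_0(X)_\Q$, and $q_*$ is injective on this group. If $\CH_0(Y)=\Z$, then $\CH_0(E\times Y)=\CH_0(E)$. Hence the kernel of the Abel--Jacobi map of $X$ is torsion. It is zero by Roitman's theorem \cite{Roi80}.
\end{proof}

\begin{definition}\label{def:group}
Fix a non-zero Beauville class $\chi\colon\Pi\to\Z/p$. We define
$$\Lambda_p:=\Lambda(S\times S,\chi\times\chi)=\{(m_1,m_2,\gamma_1,\gamma_2)\in\Z^2\times\Pi^2\mid m_i\equiv\chi(\gamma_i)\bmod p\}.$$
\end{definition}

\section{Main results}\label{sec:main}

\subsection{Degrees of curves and universal $0$-cycles}\label{subsec:main}

Let $X$ be a compact K\"ahler manifold with $\pi_1(X)=\Lambda_p$. By Lemma \ref{lem:cover}, its Albanese torus is an elliptic curve $E$, and the Albanese map $a\colon X\to E$ induces $(m_1,m_2)\colon\Lambda_p\to\Z^2$.

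The two projections $\rho_1,\rho_2\colon\Lambda_p\to\Pi$ are surjective. Their kernels have finite index in $\Z^2\times\Pi$, so they are finitely generated. By Proposition \ref{prop:maps}, they are induced by holomorphic maps $s_i\colon X\to S_i$ to Beauville surfaces. The congruences in Definition \ref{def:group} say that
\begin{equation}\label{eq:relation}
a^*\eta_i=s_i^*\chi_i\quad\text{in }H^1(X,\Z/p),\qquad i=1,2,
\end{equation}
where $\eta_1,\eta_2$ is a basis of $H^1(E,\Z/p)$ and $\chi_i$ is a Beauville class on $S_i$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(\ref{it:top}) Choose $\gamma\in\Pi$ with $\chi(\gamma)=1$. The elements $(1,0,\gamma,1)$ and $(0,1,1,\gamma)$ of $\Lambda_p$ commute, and define a section $\Z^2\to\Lambda_p$ of $a_*$. The image of the fundamental class of $\Z^2$ lies in $H_2(\Lambda_p,\Z)$. By Hopf's theorem it lifts to a class $\delta\in H_2(X,\Z)$. The varieties $E$ and $S_i$ are aspherical, and the composite of the section with $\rho_i$ factors through $\Z$. Hence
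\begin{equation}\label{eq:delta}
a_*\delta=\pm[E],\qquad s_{1*}\delta=0,\qquad s_{2*}\delta=0.
\end{equation}

(\ref{it:deg}) Let $Z$ be the normalization of an irreducible curve in $X$, and let $n$ be its degree over $E$. Corollary \ref{cor:curves}, applied to $E$, provides a non-zero class $\eta\in V$. By \eqref{eq:relation},
$$n\int_E\eta\cup\eta_i=\int_Za^*\eta\cup s_i^*\chi_i=0\quad\text{in }\Z/p,\qquad i=1,2.$$
The cup product on $H^1(E,\Z/p)$ is non-degenerate, so $p$ divides $n$.

(\ref{it:univ}) Suppose that $\Gamma$ is a universal $0$-cycle. Then $\Gamma^*\circ a^*$ is the identity of $H^1(E,\Z)$, and hence of $H^1(E,\Z/p)$. By \eqref{eq:relation},
$$\eta_i=\Gamma^*s_i^*\chi_i=\bigl((\Id\times s_i)_*\Gamma\bigr)^*\chi_i\in B(E),\qquad i=1,2.$$
Thus $\dim B(E)=2$, which contradicts Theorem \ref{thm:key}.

It remains to give examples. For any elliptic curve $E$, the aspherical fivefold $X_E:=X(E,S\times S,\chi\times\chi)$ has fundamental group $\Lambda_p$ and Albanese variety $E$. For $2\leq d\leq4$, take a smooth complete intersection of ample divisors in $X_E$ and apply the Lefschetz hyperplane theorem. For $d>5$, take $X_E\times\PP^{d-5}$.
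\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threefold}]
Take $p=5$ and $T=X(E,S,\tau)$. Since $\CH_0(S)=\Z$, Lemma \ref{lem:cover} shows that $\CH_0(T)$ is representable and that $\Alb(T)=E$.

Let $X$ be smooth projective with fundamental group $\Lambda(S,\tau)$, and let $a\colon X\to A$ be its Albanese map. Then $A$ is an elliptic curve. The projection $\Lambda(S,\tau)\to\Pi$ is surjective with kernel $5\Z^2$, so Proposition \ref{prop:maps} gives a morphism $s\colon X\to S'$. By the definition of $\Lambda(S,\tau)$, every class in $a^*H^1(A,\Z/5)$ is the pullback under $s$ of a Beauville class. As in the proof of (\ref{it:univ}) above, a universal $0$-cycle would give $B(A)=H^1(A,\Z/5)$. This contradicts Theorem \ref{thm:key}.
\end{proof}

\subsection{The integral Hodge conjecture}

We use the notation of \S\ref{subsec:main}.

\begin{lemma}\label{lem:forms}
Let $X$ be a compact K\"ahler manifold with $\pi_1(X)=\Lambda_p$ and $b_2(X)\leq b_2(\Lambda_p)+1$. Then
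$$H^{2,0}(X)=s_1^*H^{2,0}(S_1)\oplus s_2^*H^{2,0}(S_2).$$
\end{lemma}

\begin{proof}
The holomorphic map $h=(a,s_1,s_2)\colon X\to E\times S_1\times S_2$ has aspherical target and induces the inclusion $\Lambda_p\subset\Z^2\times\Pi^2$. By Lemma \ref{lem:cover} and Hopf's theorem, $h^*$ is injective on $H^2(-,\Q)$, with image of dimension $b_2(\Lambda_p)$. Its cokernel is a Hodge structure of weight $2$ and rank at most one, so it has type $(1,1)$. Thus $h^*$ is bijective on holomorphic $2$-forms. We conclude by the K\"unneth formula, since $b_1(S_i)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ihc}]
(\ref{it:nontorsion}) By \eqref{eq:delta} and Lemma \ref{lem:forms}, $\delta$ is a Hodge class of degree $\pm1$ over $E$. Torsion classes have degree zero, and algebraic classes have degree divisible by $p$. So $\delta$ is not algebraic modulo torsion. The examples in the proof of Theorem \ref{thm:main} have $b_2=b_2(\Lambda_p)$ for $3\leq d\leq5$, and $b_2=b_2(\Lambda_p)+1$ for $d>5$.

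(\ref{it:torsion}) Let $X$ be homotopy equivalent to $S\times C$, where $C$ has genus $g$. Proposition \ref{prop:maps}, applied to the projection $\Pi\times\pi_1(C)\to\Pi$, gives a morphism $s\colon X\to S'$. The Albanese map $a\colon X\to A$ identifies $H^1(A,\Z/p)$ with $H^1(C,\Z/p)$. Let $V\subset H^1(A,\Z/p)$ be as in Corollary \ref{cor:curves}, and consider
$$\kappa\colon H_2(X,\Z)\longrightarrow\Hom(V,G),\qquad z\longmapsto\Bigl(\eta\mapsto\int_za^*\eta\cup s^*\tau_{S'}\Bigr).$$
By that corollary, $\kappa$ vanishes on algebraic classes. The K\"unneth summand $H_1(S,\Z)\otimes H_1(C,\Z)$ of $H_2(X,\Z)$ is finite. The map $\kappa$ is surjective on it, because $\tau\colon H_1(S,\Z)\to G$ is surjective. Since $\dim\Hom(V,G)\geq2g$, the claim follows.
\end{proof}

\subsection{Restrictions on the topology of projective manifolds}

\begin{proof}[Proof of Corollary \ref{cor:topology}]
(\ref{it:chern}) Let $F$ be a smooth fibre of $a\colon X\to E$. Its normal bundle is trivial. So each Chern number of $F$ is the degree over $E$ of a monomial in the Chern classes of $X$. That monomial is the class of an algebraic $1$-cycle, and Theorem \ref{thm:main} applies.

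The curve in the Stein factorization of $a$ has genus one, since $b_1(X)=2$. It is \'etale over $E$, and $a_*$ is surjective on fundamental groups, so it equals $E$. Hence $F$ is connected. For a surface we get $2-2g(F)\equiv0$ modulo $p$.

(\ref{it:symplectic}) Let $Y\subset X_E$ be a threefold as in the proof of Theorem \ref{thm:main}, with $p=5$, and fix a K\"ahler form on it. Add to $\delta$ the class $5n[Z]$, where $Z\subset Y$ is a curve and $n$ is large. The resulting class has positive area, and its degree over $E$ is prime to $5$. In real dimension at least $6$, every class of positive area is represented by a connected embedded symplectic surface \cite[Theorem 1.1]{Li08}. Let $\Sigma$ be such a surface, and let $M$ be the symplectic blow-up of $Y$ along $\Sigma$; see \cite{McD84}.

Then $\pi_1(M)=\Lambda_5$ and $b_2(M)=b_2(\Lambda_5)+1$. Let $e\in H^2(M,\Z)$ be the exceptional class, and let $f\in H^2(M,\Z)$ be the product of a basis of $H^1(M,\Z)$. We have
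$$\int_Me^2\cup f=\pm\deg(\Sigma/E)\not\equiv0\pmod5.$$

Suppose that a compact K\"ahler manifold $X$ is homotopy equivalent to $M$. Beauville surfaces have $p_g=0$ when $p=5$, so $H^{2,0}(X)=0$ by Lemma \ref{lem:forms}. Hence $X$ is a projective threefold and $e$ is a divisor class. Then $e^2$ is an algebraic $1$-cycle whose degree over the Albanese curve of $X$ is prime to $5$. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{EGFS25}

\bibitem[Ale26]{Ale26} T. Alexandrou, \emph{A surface with representable $\CH_0$-group but no universal zero-cycle}, arXiv:2602.13435 (2026).

\bibitem[AH62]{AH62} M. F. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem[Bea78]{Bea78} A. Beauville, \emph{Surfaces alg\'ebriques complexes}, Ast\'erisque \textbf{54} (1978).

\bibitem[BO20]{BO20} O. Benoist and J. C. Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. \textbf{95} (2020), 27--35; arXiv:1802.01845.

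\bibitem[BE96]{BE96} S. Bloch and H. Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. \textbf{304} (1996), 303--314.

\bibitem[Cat00]{Cat00} F. Catanese, \emph{Fibred surfaces, varieties isogenous to a product and related moduli spaces}, Amer. J. Math. \textbf{122} (2000), 1--44.

\bibitem[Cat03]{Cat03} F. Catanese, \emph{Fibred K\"ahler and quasi-projective groups}, Adv. Geom. (2003), suppl., S13--S27; arXiv:math/0307065.

\bibitem[Col84]{Col84} R. Coleman, \emph{Hodge--Tate periods and $p$-adic abelian integrals}, Invent. Math. \textbf{78} (1984), 351--379.

\bibitem[Del74]{Del74} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES \textbf{43} (1974), 273--307.

\bibitem[EGFS25]{EGFS25} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704 (2025).

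\bibitem[Far08]{Far08} L. Fargues, \emph{L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld et applications cohomologiques}, in: L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld, Progr. Math. \textbf{262}, Birkh\"auser, 2008.

\bibitem[Kim05]{Kim05} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. \textbf{331} (2005), 173--201.

\bibitem[Kol92]{Kol92} J. Koll\'ar et al., \emph{Trento examples}, in: Classification of irregular varieties, Lecture Notes in Math. \textbf{1515}, Springer, 1992, 134--139.

\bibitem[Li08]{Li08} T.-J. Li, \emph{Existence of symplectic surfaces}, arXiv:0812.4929.

\bibitem[McD84]{McD84} D. McDuff, \emph{Examples of simply-connected symplectic non-K\"ahlerian manifolds}, J. Differential Geom. \textbf{20} (1984), 267--277.

\bibitem[Roi80]{Roi80} A. A. Roitman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. \textbf{111} (1980), 553--569.

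\bibitem[Sch98]{Sch98} C. Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. \textbf{311} (1998), 493--500.

\bibitem[Tot97]{Tot97} B. Totaro, \emph{Torsion algebraic cycles and complex cobordism}, J. Amer. Math. Soc. \textbf{10} (1997), 467--493.

\bibitem[Tot13]{Tot13} B. Totaro, \emph{On the integral Hodge and Tate conjectures over a number field}, Forum Math. Sigma \textbf{1} (2013), e4.

\bibitem[Voi25]{Voi25} C. Voisin, \emph{Varieties with representable $\CH_0$-group and a question of Colliot-Th\'el\`ene}, arXiv:2508.02331 (2025).

\end{thebibliography}

\end{document}
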